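\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\Shv}{\on{Shv}}\nc{\Rep}{\on{Rep}}\nc{\LocSys}{\on{LocSys}}
\nc{\QCoh}{\on{QCoh}}\nc{\Coh}{\on{Coh}}\nc{\IndCoh}{\on{IndCoh}}\nc{\Dmod}{\on{D-mod}}
\nc{\Hom}{\on{Hom}}\nc{\Loc}{\on{Loc}}\nc{\Sp}{\on{Sp}}\nc{\ins}{\on{ins}}\nc{\act}{\on{act}}
\nc{\Poinc}{\on{Poinc}}\nc{\coeff}{\on{coeff}}\nc{\Eis}{\on{Eis}}\nc{\IC}{\on{IC}}
\nc{\Gr}{\on{Gr}}\nc{\Sph}{\on{Sph}}\nc{\Vect}{\on{Vect}}\nc{\ev}{\on{ev}}
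\nc{\Nilp}{{\on{Nilp}}}\nc{\Ran}{{\on{Ran}}}\nc{\dr}{{\on{dR}}}\nc{\temp}{{\on{temp}}}\nc{\restr}{{\on{restr}}}
\nc{\cG}{{\check G}}\nc{\cH}{{\check H}}\nc{\cP}{{\check P}}\nc{\cM}{{\check M}}
\nc{\bR}{\mathbf R}\nc{\bM}{\mathbf M}\nc{\bQ}{\mathbf Q}\nc{\bJ}{\mathbf J}
\nc{\sfe}{\mathsf e}\nc{\sO}{\mathsf O}\nc{\sP}{\mathsf P}\nc{\sft}{\mathsf t}\nc{\sfs}{\mathsf s}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CS}{\mathcal S}\nc{\CW}{\mathcal W}
\nc{\BA}{\mathbb A}\nc{\BD}{\mathbb D}\nc{\BL}{\mathbb L}\nc{\BP}{\mathbb P}
\nc{\fg}{\mathfrak g}\nc{\fm}{\mathfrak m}
\nc{\hl}{\overset{\leftarrow}h{}}\nc{\hr}{\overset{\rightarrow}h{}}

\begin{document}

\title{Geometric Langlands theory for all $\ell$-adic sheaves}
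\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a curve in positive characteristic, we construct a spectral counterpart of the entire category of $\ell$-adic sheaves on $\Bun_G$, with no condition on singular support, and we prove the resulting Langlands equivalence. As a consequence, tempered $\ell$-adic sheaves carry a tensor product and satisfy Langlands functoriality.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{Starting point}

Let $X$ be a smooth, connected, complete curve and $G$ a connected reductive group. In characteristic zero, the papers \cite{GLC} describe \emph{all} D-modules on $\Bun_G$:
\begin{equation}\label{e:dR}
\Dmod(\Bun_G)\simeq \IndCoh_\Nilp(\LocSys^\dr_\cG).
\end{equation}
For $\ell$-adic sheaves in characteristic $p$, the statement proposed in \cite{AGKRRV1} is
\begin{equation}\label{e:restr}
\Shv_\Nilp(\Bun_G)\simeq \IndCoh_\Nilp(\LocSys^\restr_\cG).
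\end{equation}
Away from small characteristics, it has been established in \cite{GR} and \cite{OAI}.

\medskip

Unlike \eqref{e:dR}, the equivalence \eqref{e:restr} concerns a small part of the automorphic category. In general, $\Shv_\Nilp(\Bun_G)$ contains neither the $\delta$-sheaves nor the Whittaker sheaf. Correspondingly, $\LocSys^\restr_\cG$ places each irreducible local system in a component of its own. This leaves a basic question, raised in \cite[Sect.~1.1]{Ga2}:

\medskip

\noindent--What is the spectral side for the whole of $\Shv(\Bun_G)$?

\ssec{Summary}

\sssec{}
Our answer starts from the following fact. In characteristic zero, $\QCoh(\LocSys^\dr_\cG)$ is the category of modules over an idempotent algebra in $\Rep(\cG)_\Ran$, i.e., over a certain system of D-modules on the powers of $X$. These D-modules come from $\ell$-adic sheaves. So, if $X$ lives in characteristic $p$, we can lift it and take their nearby cycles.

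The result is an idempotent algebra $\sO$ in the $\ell$-adic version of $\Rep(\cG)_\Ran$. We define
$$\QCoh(\LocSys^\ell_\cG):=\sO\on{-mod}(\Rep(\cG)_\Ran).$$
Applying the same procedure to spectral Eisenstein series, we obtain a subcategory $\Coh_\Nilp(\LocSys^\ell_\cG)$. Its ind-completion is denoted $\IndCoh_\Nilp(\LocSys^\ell_\cG)$.

\sssec{}
Our main result, Theorem \ref{t:main}, is an equivalence
\begin{equation}\label{e:main}
\Shv(\Bun_G)\simeq \IndCoh_\Nilp(\LocSys^\ell_\cG),
\end{equation}
compatible with the Hecke action. It identifies the tempered subcategory with $\QCoh(\LocSys^\ell_\cG)$. It holds in every genus, under the assumptions on $p$ listed in Sect.~\ref{ss:conv}.

\sssec{}
Several consequences can be stated without mentioning $\LocSys^\ell_\cG$; see Sect.~\ref{s:appl}.

\smallskip

\noindent(i) The functor of Whittaker coefficients is fully faithful on tempered sheaves, and also on compact ones.

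\smallskip

\noindent(ii) The category $\Shv(\Bun_G)^\temp$ is rigid symmetric monoidal, and its unit is the Whittaker sheaf.

\smallskip

\noindent(iii) For an embedding of dual groups $\cH\subset\cG$, we have
$$\Shv(\Bun_H)^\temp\simeq \Rep(\cH)_\Ran\underset{\Rep(\cG)_\Ran}\otimes\Shv(\Bun_G)^\temp.$$

Our proof does not use \eqref{e:restr}. On the contrary, \eqref{e:main} and the results of \cite{GR} imply it.

\begin{rem}
We do not claim that $\LocSys^\ell_\cG$ is a prestack over $\overline{\mathbb Q}_\ell$. It is a space only in the sense that its tensor category of quasi-coherent sheaves is given. Also, its definition uses a lift of $X$. That it does not depend on the lift is a consequence of the theorem.
\end{rem}

\ssec{The method}
The main object of the proof is a \emph{universal} Hecke eigensheaf $\CA$. It is a sheaf on $\Bun_G$ with coefficients in $\Rep(\cG)_\Ran$.

In characteristic zero, \eqref{e:dR} gives an inversion formula. It says that a tempered sheaf is the Poincar\'e series of its integral against $\CA$. This is an identity between kernels, and it survives specialization. It remains to see that $\CA$ does not vanish on any part of $\LocSys^\ell_\cG$, including parts that might contain no ordinary local system. This is Theorem \ref{t:cons}.

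\ssec{Some antecedents}

\sssec{}
The strategy of specializing from characteristic zero is due to Gaitsgory and Raskin \cite{GR}. So is the idea that the diagonal of $\Bun_G$ controls this process, and we use their local acyclicity theorems. The projector from which $\CA$ is built is Beilinson's, in the form given in \cite{AGKRRV1}. The pairing by compactly supported cohomology comes from \cite{AGKRRV2}. See \cite{Sch} for an exposition of this circle of ideas.

\sssec{}
The geometry in Sect.~\ref{s:cons} is taken from \cite{OAI}, which builds on \cite[Sect.~20]{AGKRRV1}. It consists of a pair of Hecke modifications, a quadratic local equation, and a slice through the support. In \cite{OAI} it is applied to a constructible sheaf attached to one component of $\LocSys^\restr_\cG$. Our sheaf $\CA$ is not constructible, and its coefficients are not vector spaces, so we give the argument in full.

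\ssec{Contents}
Sect.~\ref{s:Hecke} sets up the formalism, and Sect.~\ref{s:zero} collects what we need from characteristic zero. In Sect.~\ref{s:spec} we define the spectral side and state the main theorem. In Sect.~\ref{s:proof} we reduce it to Theorem \ref{t:cons}, which is proved in Sect.~\ref{s:cons}. Sect.~\ref{s:appl} contains the applications.

\ssec{Notations and conventions}\label{ss:conv}

\sssec{}
The ground field $k$ is algebraically closed, of characteristic $p\ne\ell$, and of cardinality at most the continuum. We assume that $p$ is very good for $G$. We also impose the conditions of \cite[Sects.~14.4.1 and D.1.1]{AGKRRV1}, which are the standing assumptions of \cite{GR}. For a given root datum, this excludes finitely many $p$, independently of $X$.

\sssec{}
We put $\sfe=\overline{\mathbb Q}_\ell$ and trivialize Tate twists. The categories $\Shv(-)$ are those of \cite{AGKRRV1}. The symbol $\otimes$ between sheaves means the $*$-tensor product, and $\Hom$ denotes the complex of maps. We write $\Delta$ for the diagonal of $\Bun_G$, and $\tau$ for the Cartan involution of $\cG$.

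We fix a square root of the canonical bundle. We denote by $\CW\in\Shv(\Bun_G)^c$ the Whittaker sheaf, called $\Poinc^{\on{Vac}}_!$ in \cite{GR}.

\section{The Hecke action with parameters}\label{s:Hecke}

In this section the ground field is algebraically closed, of any characteristic other than $\ell$.

\ssec{Sheaves with coefficients in $\Rep(\cG)_\Ran$}

\sssec{}
For an algebraic stack $Y$ locally of finite type, set
$$\bR(Y):=\underset{(I\to J)\in\on{TwArr}(\on{fSet})}{\on{colim}}\ \Rep(\cG)^{\otimes I}\otimes\Shv(X^J\times Y),\qquad \bM(Y):=\Shv(\Bun_G\times Y),$$
see \cite[Sects.~11.1 and 13.6]{AGKRRV1}. The transition functors are given by tensor product of representations and by direct image along diagonals. We denote by $\ins_{I\to J}$ the functors into the colimit.

We omit $Y$ when it is a point. Thus $\bR=\Rep(\cG)_\Ran$. It is a compactly generated rigid symmetric monoidal category \cite[Sect.~11.3]{AGKRRV1}, and it acts on each $\bR(Y)$. We write both operations as $\otimes$.

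\sssec{}
Consider $*$-pullback and $!$-pushforward in the variable $Y$, and tensor product by objects of $\Shv(Y)$. We call these the \emph{parameter operations}. They commute with the transition functors, so they define $\bR$-linear functors on the categories $\bR(Y)$. Base change, the projection formula and the open-closed triangles hold, because they hold term by term.

\begin{lem}\label{l:cons}
Let $\pi:Y'\to Y$ be a map of schemes of finite type. If $\pi$ is surjective, then $\pi^*$ is conservative on $\bR(Y)$. If $\pi$ is finite, then $\pi_*$ is conservative on $\bR(Y')$.
\end{lem}

\begin{proof}
We are free to stratify $Y$. After doing so, a surjective map has a finite surjective multisection, and a finite map is \'etale up to a universal homeomorphism. For $\pi$ finite \'etale, the identity is a retract of $\pi^*\pi_*$. If $\pi$ is also surjective, the identity is a retract of $\pi_*\pi^*$.
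\end{proof}

\ssec{The universal projector}

\sssec{}
An object $V\in\Rep(\cG)^{\otimes J}$ acts on $\Shv(X^J\times\Bun_G\times Y)$ by
$$V*\CG:=(s\times\hr)_!\bigl((s\times\hl)^*\CG\otimes\CS_V\bigr).$$
Here $\hl,\hr$ and $s$ are the projections from the Hecke stack to $\Bun_G$ and to $X^J$, and $\CS_V$ is the Satake sheaf. This agrees with the action defined by $!$-pullbacks, since $\CS_V$ is universally locally acyclic (ULA); see \cite[Sect.~1]{AGKRRV2}. We put $\on H_V(\CF):=V*(\sfe_{X^J}\boxtimes\CF)$.

Following these actions by direct image along $X^J$, we obtain an $\bR$-linear functor
$$\act:\bR(\Bun_G\times Y)\to\bM(Y).$$
We write $r\star\CF:=\act(r\boxtimes\CF)$, where either $r$ or $\CF$ may depend on $Y$. For $Y=\on{pt}$, this is the usual action of $\bR$ on $\bM$.

\sssec{}
Let $\Poinc:\bR(Y)\to\bM(Y)$ be the functor $r\mapsto r\star\CW$, and let $\coeff$ be its right adjoint. Let
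$$\sP:\bM(Y)\to\bR(\Bun_G\times Y)$$
be the right adjoint of $\act$. Both right adjoints are continuous, and hence $\bR$-linear, since $\bR$ is rigid.

The identity functor of $\bR(-)$ is the colimit of the functors $\ins\circ\ins^R$. Therefore
\begin{equation}\label{e:P}
\sP(\CF)\simeq\underset{I\to J}{\on{colim}}\ \ins_{I\to J}\circ(\act\circ\ins_{I\to J})^R(\CF)
\simeq\underset{I\to J}{\on{colim}}\ \ins_{I\to J}\Bigl(\bigoplus_V V\otimes\on H_{V^\vee}(\CF)[2|J|]\Bigr),
\end{equation}
where $V$ runs over the irreducible representations of $\cG^I$, and $V^\vee$ is restricted to $\cG^J$. This is Beilinson's projector of \cite[Sect.~15.3]{AGKRRV1}, before any local system has been substituted into it.

The functor $\sP$ commutes with the parameter operations. Indeed, $\act$ does, and the resulting natural transformations are isomorphisms on each term of \eqref{e:P}.

\ssec{Kernels}

\sssec{}
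Take $Y=\Bun_G$. Let $\CK$ be an object of $\bR(\Bun_G)$ or of $\bM(\Bun_G)$, and let $\CF\in\bM$. We denote by $\CK\circ\CF$ the $!$-direct image of $\CK\otimes\CF$ along the parameter. It is an object of $\bR$ or of $\bM$, respectively. By base change,
\begin{equation}\label{e:kernels}
\Delta_!\sfe\circ\CF\simeq\CF,\qquad (\CK\star\CG)\circ\CF\simeq(\CK\circ\CF)\star\CG\quad\text{for }\CK\in\bR(\Bun_G),\ \CG\in\bM.
\end{equation}

\sssec{}
Applying $\on H_V$ to $\Delta_!\sfe$ in the first variable gives the same result as applying $\on H_{\tau V}$ in the second. Indeed, both are the $!$-direct image of $\CS_V$ to $X^J\times\Bun_G\times\Bun_G$. This identification is functorial in $V$ and $J$; see \cite{AGKRRV2} and \cite[Sect.~18.5]{AGKRRV1}. By \eqref{e:P} we obtain
\begin{equation}\label{e:sym1}
\sP^{(1)}(\Delta_!\sfe)\simeq\tau\sP^{(2)}(\Delta_!\sfe)\quad\text{in }\bR(\Bun_G\times\Bun_G),
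\end{equation}
where the superscript indicates the variable. Integrating against $\CG\boxtimes\CF$, we get
\begin{equation}\label{e:sym2}
\sP(\CF)\circ\CG\simeq\tau\sP(\CG)\circ\CF.
\end{equation}

\section{Characteristic zero}\label{s:zero}

In this section $X$ is a curve over a field $K$, and we fix isomorphisms $K\simeq\mathbb C\simeq\sfe$ and a point $x_0\in X$. The subscript $K$ refers to $\ell$-adic sheaves, and the superscript $\dr$ to all D-modules.

\ssec{Temperedness}\label{ss:temp}

\sssec{}
Let $\Sph$ be the ind-completion of the equivariant constructible derived category of the affine Grassmannian at $x_0$. It is a rigid monoidal category, compactly generated by the sheaves $\IC_V$, and it acts on $\bM(Y)$. Derived Satake identifies it with $\IndCoh((\on{pt}\times_{\check\fg}\on{pt})/\cG)$; see \cite[Sect.~12]{AG}.

Let $\Sph^\temp$ be the two-sided ideal corresponding to $\QCoh$. It is generated by the objects $\IC_V\star\sfs$, where $\sfs$ is the compact object corresponding to the structure sheaf. A compact object $h$ lies in $\Sph^\temp$ if and only if $\bigoplus_V\Hom(\IC_V,h)$ has finite-dimensional cohomology. Hence $\Sph^\temp$ is stable under the anti-involution $h\mapsto h^t$ given by inversion on the loop group.

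\sssec{}
Let $\sft\to\mathbf 1$ be the projection of the unit to $\Sph^\temp$. An object $\CF$ of a module category is called \emph{tempered} if $\sft\star\CF\overset\sim\to\CF$. It is called \emph{anti-tempered} if $\sft\star\CF=0$, in which case it is killed by all of $\Sph^\temp$. The functor $\sft\star-$ is right adjoint to the embedding of the tempered objects. The cone of $\sft\star\CF\to\CF$ is anti-tempered.

\ssec{Recollections on D-modules}

\sssec{}
Let $\cP\subseteq\cG$ be a standard parabolic with Levi quotient $\cM$, and let $V$ be an irreducible representation of $\cM$. Taking the fiber at $x_0$ produces from $V$ a vector bundle on $\LocSys^\dr_\cP$. Let $E_{P,V}\in\Coh_\Nilp(\LocSys^\dr_\cG)$ be its direct image.

The objects $E_{P,V}$ generate $\IndCoh_\Nilp(\LocSys^\dr_\cG)$ as a module over $\QCoh(\LocSys^\dr_\cG)$. Indeed, the direct images of the categories $\QCoh(\LocSys^\dr_\cP)$ generate it, by \cite[Sect.~13.3]{AG}. Moreover, the map $\LocSys^\dr_\cP\to\LocSys^\dr_\cG\times\on{pt}/\cP$ is affine, and $\Rep(\cP)$ is generated by $\Rep(\cM)$. The claim now follows from the projection formula.

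\sssec{}
We will use the following results.

\smallskip

\noindent(D1) The symmetric monoidal functor $\Loc:\bR^\dr\to\QCoh(\LocSys^\dr_\cG)$ has a continuous, fully faithful right adjoint $\Gamma$ \cite[Proposition 4.3.4]{Ga1}. Thus $\Gamma(\CO)$ is an idempotent algebra, and $\QCoh(\LocSys^\dr_\cG)$ is its category of modules.

\smallskip

\noindent(D2) There is an $\bR^\dr$-linear equivalence $\BL_G$ as in \eqref{e:dR}, which sends $\CW$ to $\CO$ and is compatible with Eisenstein series \cite{GLC}. Put $\CG_{P,V}:=\BL_G^{-1}(E_{P,V})$. By this compatibility, $\CG_{P,V}$ is obtained from the Whittaker sheaf of $M$ by applying a Hecke functor at $x_0$, a translation of $\Bun_M$, a shift on each component, and the functor $\Eis_!$.

\smallskip

\noindent(D3) A D-module on $\Bun_G$ is anti-tempered if and only if it is killed by $\coeff$ \cite{FR}. Together with (D1) and (D2), this gives $\Poinc\circ\coeff\simeq\sft\star-$.

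\smallskip

\noindent(D4) A $*$-extension from a quasi-compact open substack of $\Bun_G$ is tempered \cite{Be}.

\smallskip

\noindent(D5) There is an integer $n_0$ such that $(\Hom(\CW,-)\otimes\on{Id})(\Delta_!\sfe)\simeq\CW[n_0]$ \cite{Lin}.

\ssec{Passage to $\ell$-adic sheaves}

\sssec{}
The comparison with Betti sheaves \cite[Sect.~6.1]{BBD} and Riemann--Hilbert give fully faithful functors $\Shv(Y)\to\Dmod(Y)$. They commute with the six operations on constructible objects. In particular, they commute with the transition functors that define $\bR(Y)$, and with the right adjoints of these. Hence we obtain fully faithful functors
$$\bR_K(Y)\to\bR^\dr\otimes\Dmod(Y),\qquad\bM_K(Y)\to\Dmod(\Bun_G)\otimes\Dmod(Y).$$
They commute with $\star$, and with $\sP$ by \eqref{e:P}.

For a compact $\CG\in\bM_K$, they also commute with the right adjoint of $r\mapsto r\star\CG$. Indeed, the components of this right adjoint are Hecke functors followed by $\Hom(\CG,-)$ along $\Bun_G$, and $\CG$ is built from $!$-direct images of constructible complexes on schemes. In particular, they commute with $\coeff$.

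\sssec{}
By (D2), each $\CG_{P,V}$ is a compact object of $\bM_K$. We conclude that
$$\sO_K:=\Gamma(\CO)\simeq\coeff(\CW)\quad\text{and}\quad\Gamma(E_{P,V})\simeq\coeff(\CG_{P,V})$$
belong to $\bR_K$. Let $\bQ_K(Y)\subset\bR_K(Y)$ be the full subcategory of $\sO_K$-modules. Set
$$\CA_K:=\tau\sP(\CW)[n_0]\in\bR_K(\Bun_G).$$
For $V\in\Rep(\cG)$, let $\CE_V\in\bR(X)$ be the tautological object $\ins_{*\to*}(V\otimes(\Delta_X)_*\sfe)$.

\begin{prop}\label{p:zero}\hfill

\noindent{\em(a)} The functor $\Poinc$ identifies $\bQ_K(Y)$ with $\bM_K(Y)^\temp$, and $\Poinc\circ\coeff\simeq\sft\star-$.

\noindent{\em(b)} We have $\CA_K\in\bQ_K(\Bun_G)$, $\ \CA_K\star\CW\simeq\sft\star\Delta_!\sfe$, and $\CA_K\circ\CW\simeq\sO_K$.

\noindent{\em(c)} For $V\in\Rep(\cG)$, we have $\on H_V(\CA_K)\simeq\CE_{\tau V}\boxtimes\CA_K$ in $\bR_K(X\times\Bun_G)$.

\noindent{\em(d)} The objects $r\star\CG_{P,V}$, for $r\in\bR_K(Y)$, generate $\bM_K(Y)$ under colimits.
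\end{prop}

\begin{proof}
Point (a) follows from (D1)--(D3), since the comparison functors commute with $\Poinc$ and $\coeff$.

For (b) we compute with D-modules. By adjunction, $\coeff\simeq(\on{Id}\otimes\Hom(\CW,-))\circ\sP$. Hence \eqref{e:sym1} and (D5) give $\coeff(\Delta_!\sfe)\simeq\CA_K$, and the first two assertions follow from (a). By \eqref{e:kernels} we get $(\CA_K\circ\CW)\star\CW\simeq\CW$. So the third assertion follows from (a) as well.

Point (c) can also be checked with D-modules. There it is the Hecke property of the projector; see \cite[Sects.~11.5 and 15.2]{AGKRRV1}.

For (d), let $\CF$ be right orthogonal to the given objects. Then $\CF$ is killed by the right adjoints of all the functors $r\mapsto r\star\CG_{P,V}$, and so is its image among D-modules. The $\CG_{P,V}$ generate $\Dmod(\Bun_G)$ over $\bR^\dr$, so $\CF=0$.
\end{proof}

\section{The spectral side in characteristic $p$}\label{s:spec}

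We return to a curve $X$ over $k$. Categories and objects without a subscript refer to $k$.

\ssec{Specialization}

\sssec{}
Let $K$ be an algebraic closure of the fraction field of the Witt vectors $W(k)$. By our assumption on $k$, it is isomorphic to $\mathbb C$. Let $S$ be the spectrum of the integral closure of $W(k)$ in $K$. Choose lifts to $S$ of $X$, of the square root of the canonical bundle, and of a point $x_0$.

For a scheme or stack over $S$, let $j$ and $i$ denote the embeddings of the generic and the special fiber. Put $\Sp:=i^*j_*$.

\sssec{}
The functor $j_*$ is continuous and fully faithful. We call the objects in its image \emph{acyclic}. By \cite[Theorem 4.1 and Corollary 4.2]{HS}, $j_*$ identifies constructible complexes on the generic fiber with complexes that are ULA over $S$. Moreover, acyclic objects are preserved by smooth pullback, proper pushforward and external product. The functor $\Sp$ commutes with these three operations, and with Verdier duality on constructible complexes.

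We need the following results of \cite[Sects.~4--7]{GR}.

\begin{thm}[Gaitsgory--Raskin]\label{t:GR}\hfill

\noindent{\em(a)} The Satake sheaves $\CS_V$ over $S$ are ULA, and $\Sp$ commutes with the Hecke functors.

\noindent{\em(b)} We have $\Sp(\CW_K)\simeq\CW$ and $\Sp\circ\Eis_!\simeq\Eis_!\circ\Sp$.

\noindent{\em(c)} The sheaf $\Delta_!\sfe$ on $\Bun_G\times_S\Bun_G$ is ULA over $S$.
\end{thm}

\sssec{}
The definitions of $\bR(Y)$, $\act$, $\star$ and $\circ$ make sense over $S$. They commute with $j^*$ and $i^*$, since they involve only $*$-pullbacks, tensor products and $!$-pushforwards. The functor $j_*$ is defined on $\bR(Y)$ term by term, and $\otimes$, $\act$ and $\star$ preserve acyclic objects.

Therefore $\Sp:\bR_K\to\bR$ is symmetric monoidal, and $\Sp$ commutes with $\act$ and $\star$. It also commutes with $\sP$, because the natural transformation $\Sp\circ\sP\to\sP\circ\Sp$ is an isomorphism on each term of \eqref{e:P}.

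We let $h\in\Sph$ act over $S$ through $j_*h$, and over $k$ through $\Sp(h)$. These actions commute with the parameter operations. In this way the notions of Sect.~\ref{ss:temp} apply to $\bM(Y)$, and $\Sp$ preserves tempered objects.

\ssec{Definition and statement}

\sssec{}
The object $\sO:=\Sp(\sO_K)$ is an idempotent commutative algebra in $\bR$. We define
$$\QCoh(\LocSys^\ell_\cG):=\bQ:=\sO\on{-mod}(\bR).$$
It is a full subcategory of $\bR$, and it is rigid symmetric monoidal with unit $\sO$. We define
$$\Coh_\Nilp(\LocSys^\ell_\cG)\subset\QCoh(\LocSys^\ell_\cG)$$
to be the thick subcategory generated by the objects $r\otimes\Sp(\Gamma(E_{P,V}))$, for $r\in\bR^c$. We let $\IndCoh_\Nilp(\LocSys^\ell_\cG)$ be its ind-completion.

If we omit $\Sp$ and work with D-modules, these definitions give back the usual categories attached to $\LocSys^\dr_\cG$.

\begin{mainthm}\label{t:main}\hfill

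\noindent{\em(a)} The functor $\Poinc:\bR\to\bM$ factors through $\sO\otimes-:\bR\to\bQ$. It induces an equivalence
$$\QCoh(\LocSys^\ell_\cG)\simeq\Shv(\Bun_G)^\temp.$$

\noindent{\em(b)} The functor $\coeff$ identifies $\Shv(\Bun_G)^c$ with $\Coh_\Nilp(\LocSys^\ell_\cG)$. Hence there is an equivalence of $\Rep(\cG)_\Ran$-module categories
$$\Shv(\Bun_G)\simeq\IndCoh_\Nilp(\LocSys^\ell_\cG).$$
\end{mainthm}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Put $\CA:=\Sp(\CA_K)\simeq\tau\sP(\CW)[n_0]$. This is an $\sO$-module in $\bR(\Bun_G)$. In this section we deduce the main theorem from the following statement, whose proof is postponed to Sect.~\ref{s:cons}.

\ssec{The tempered part}

\begin{thm}\label{t:cons}
If $\CC\in\bQ$ satisfies $\CC\otimes\CA=0$, then $\CC=0$.
\end{thm}

\sssec{}
Specializing from $K$, we see that $\CW\to\sO\star\CW$ is an isomorphism, and that the sheaves $\on H_V(\CW)$ on $X^J\times\Bun_G$ are tempered. Every $r\star\CW$ is obtained from these sheaves by parameter operations and colimits. Thus $\Poinc$ induces a functor $\bQ\to\bM^\temp$.

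This functor is conservative. Indeed, if $\CC\star\CW=0$, then
$$\tau\CC\otimes\CA\simeq\tau\sP(\CC\star\CW)[n_0]=0.$$
Since $\Loc$ commutes with $\tau$, we have $\tau\sO\simeq\sO$, and so $\tau\CC\in\bQ$. Theorem \ref{t:cons} now gives $\CC=0$.

\sssec{The inversion formula}
Define $\Phi:\bM\to\bQ$ by $\Phi(\CF):=\CA\circ\CF$. By \eqref{e:sym2}, we have $\Phi(\CF)\simeq\sP(\CF)\circ\CW[n_0]$, so $\Phi$ is $\bR$-linear.

Put $\CA_S:=j_*\CA_K$ and $\CW_S:=j_*\CW_K$. We claim that
\begin{equation}\label{e:over S}
\CA_S\star\CW_S\simeq\sft\star\Delta_!\sfe\quad\text{on }\Bun_G\times_S\Bun_G.
\end{equation}
Both sides are acyclic, the right-hand side by Theorem \ref{t:GR}(c). Their generic fibers are isomorphic by Proposition \ref{p:zero}(b). This proves the claim.

Restricting \eqref{e:over S} to the special fiber and using \eqref{e:kernels}, we obtain a functorial isomorphism
\begin{equation}\label{e:inv}
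\Phi(\CF)\star\CW\simeq\sft\star\CF,\qquad\CF\in\bM.
\end{equation}

\begin{lem}\label{l:unit}
We have $\Phi(\CW)\simeq\sO$.
\end{lem}

\begin{proof}
Let $\CN:=\CA_S\circ\CW_S$. Then $i^*\CN\simeq\Phi(\CW)$, and $j^*\CN\simeq\sO_K$ by Proposition \ref{p:zero}(b). So the map $\CN\to j_*j^*\CN$ restricts to a map $\alpha:\Phi(\CW)\to\sO$ in $\bQ$.

By \eqref{e:over S}, we have $\CN\star\CW_S\simeq\sft\star\CW_S$, which is acyclic. The object $(j_*j^*\CN)\star\CW_S$ is acyclic too. The map between them is an isomorphism on the generic fiber, so it is an isomorphism. Hence $\Poinc$ kills the cone of $\alpha$, and by conservativity this cone is zero.
\end{proof}

\sssec{Proof of Theorem \ref{t:main}(a)}
By Lemma \ref{l:unit} and $\bR$-linearity, $\Phi\circ\Poinc$ is isomorphic to the identity of $\bQ$. By \eqref{e:inv}, $\Poinc\circ\Phi$ is isomorphic to the identity of $\bM^\temp$. \qed

\sssec{}
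Passing to right adjoints, we find that $\coeff\simeq\Phi$. In particular, $\Poinc\circ\coeff\simeq\sft\star-$. So the anti-tempered objects form the kernel of $\coeff$, and they are preserved by the action of $\bR$.

For $\CF\in\bM_K$, specialize the isomorphism $\coeff(\CF)\star\CW_K\simeq\sft\star\CF$ and apply $\coeff$. We obtain
\begin{equation}\label{e:Sp coeff}
\Sp(\coeff(\CF))\simeq\coeff(\Sp(\CF)).
\end{equation}

\ssec{The entire category}

\begin{lem}\label{l:gen}
The objects $r\star\Sp(\CG_{P,V})$, for $r\in\bR^c$, are compact and generate $\bM$.
\end{lem}

\begin{proof}
By (D2) and Theorem \ref{t:GR}, the object $\Sp(\CG_{P,V})$ is the image under $\Eis_!$ of a compact object. Hence it is compact, and so is its translate by the dualizable object $r$.

Apply Proposition \ref{p:zero}(d) to $\Delta_!\sfe\in\bM_K(\Bun_G)$ and specialize. By Theorem \ref{t:GR}(c), the sheaf $\Delta_!\sfe$ over $k$ lies in the subcategory generated under colimits by the objects $\CK\star\Sp(\CG_{P,V})$, with $\CK\in\bR(\Bun_G)$. By \eqref{e:kernels}, any $\CF\in\bM$ then lies in the subcategory generated by the objects $(\CK\circ\CF)\star\Sp(\CG_{P,V})$.
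\end{proof}

\begin{lem}\label{l:orth}
If $\CF\in\bM$ is anti-tempered and $\CG\in\bM$ is compact, then $\Hom(\CF,\CG)=0$.
\end{lem}

\begin{proof}
For $r\in\bR^c$ we have $\Hom(\CF,r\star-)\simeq\Hom(r^\vee\star\CF,-)$, and $r^\vee\star\CF$ is again anti-tempered. So by Lemma \ref{l:gen} we may take $\CG=\Sp(\CG_{P,V})$.

The compact object $\CG_{P,V}$ is a $!$-extension from a quasi-compact open substack. Its Verdier dual is therefore tempered, by (D4). Hence $\BD\CG\simeq\Sp(\BD\CG_{P,V})$ is tempered.

Since $\CG$ is constructible, $\Hom(\CF,\CG)$ is the dual of $\on C_c(\Bun_G,\CF\otimes\BD\CG)$. Finally,
$$\on C_c(\Bun_G,\CF\otimes\BD\CG)\simeq\on C_c(\Bun_G,\CF\otimes(\sft\star\BD\CG))\simeq\on C_c(\Bun_G,(\sft^t\star\CF)\otimes\BD\CG),$$
which vanishes because $\sft^t\in\Sph^\temp$.
\end{proof}

\sssec{Proof of Theorem \ref{t:main}(b)}
For compact $\CF$ and $\CG$, Lemma \ref{l:orth} gives
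$$\Hom(\CF,\CG)\overset\sim\to\Hom(\sft\star\CF,\CG)\simeq\Hom(\coeff(\CF),\coeff(\CG)).$$
Thus $\coeff$ is fully faithful on $\bM^c$. By Lemma \ref{l:gen} and \eqref{e:Sp coeff}, its essential image is $\Coh_\Nilp(\LocSys^\ell_\cG)$. \qed

\section{Proof of Theorem \ref{t:cons}}\label{s:cons}

Fix $\CC\in\bQ$ with $\CC\otimes\CA=0$. We will first show that $\CC$ also kills the nearby cycles of $\CA_K$ along sufficiently generic slices of $\Bun_G$. We will then choose a slice on which these nearby cycles reduce to finitely many fibers. All schemes in this section are separated and of finite presentation over $S$, $K$ or $k$.

\ssec{Two vanishing properties}

\sssec{}
For a scheme $T$ over $S$, define
$$\Psi:\bR_K(T_K)\to\bR(T_k),\qquad\Psi(\CK):=\CC\otimes\Sp(\CK).$$
This functor commutes with smooth pullback and proper pushforward. For a sheaf $\CG$ on another scheme, we have $\Psi(\CK\boxtimes\CG)\simeq\Psi(\CK)\boxtimes\Sp(\CG)$.

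Given a map $a:T\to\Bun_G$, we write $\CA_T$ for the $*$-pullback of $\CA_K$ to $T_K$.

\begin{lem}\label{l:van}
Let $a:T\to\Bun_G$ be smooth. Then:

\noindent{\em(a)} $\Psi(\CA_T)=0$;

\noindent{\em(b)} $\Psi((b,a)^*\on H_V(\CA_K))=0$ for any map $b:T\to X$ and any $V\in\Rep(\cG)$.
\end{lem}

\begin{proof}
Point (a) follows from $\CC\otimes\CA=0$ by smooth base change.

For (b), let $\gamma:X^J\times T\to X\times X^J\times T$ be the closed embedding given by $b$. Consider the endofunctor $\Theta$ of $\bR(T)$ defined by
$$\ins_{I\to J}(V'\otimes\CG)\mapsto\ins_{*\sqcup I\to*\sqcup J}(\tau V\otimes V'\otimes\gamma_*\CG).$$
By Proposition \ref{p:zero}(c), we have $(b,a)^*\on H_V(\CA_K)\simeq\Theta(\CA_T)$. The functor $\Theta$ is $\bR$-linear and commutes with $\Sp$. So (b) follows from (a).
\end{proof}

\begin{lem}\label{l:inc}
Let $U\to\Bun_G$ be smooth. Let $Y\subset U$ be the zero locus of functions $f_0,\dots,f_m$, and let $u\in Y(k)$. Put
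$$\widetilde Y:=\Bigl\{\sum_i a_if_i=0\Bigr\}\subset U\times\BP^m.$$
If $\Psi(\CA_{\widetilde Y})$ vanishes on a neighborhood of $\{u\}\times\BP^m$, then $\Psi(\CA_Y)$ vanishes on a neighborhood of $u$.
\end{lem}

\begin{proof}
The projection $\rho:\widetilde Y\to U$ is proper, so $\Psi(\CA_U\otimes\rho_*\sfe)$ vanishes near $u$. The fibers of $\rho$ are $\BP^{m-1}$ outside $Y$, and $\rho^{-1}(Y)=Y\times\BP^m$. Hence the powers of the hyperplane class give a triangle
$$\bigoplus_{i=0}^{m-1}\sfe_U[-2i]\to\rho_*\sfe\to\sfe_Y[-2m].$$
Tensor it with $\CA_U$ and use Lemma \ref{l:van}(a).
\end{proof}

\ssec{Slices}

\sssec{}
Let $U\to\Bun_G$ be smooth. Let $\Nilp_U\subset T^*U_k$ be the image of the global nilpotent cone. It is closed and conical, and $\dim\Nilp_U\le\dim U_k$ by \cite[Appendix D]{AGKRRV1}.

\begin{prop}\label{p:slice}
Let $f_1,\dots,f_d$ be functions on $U$ that vanish at $u\in U(k)$, and let $Y$ be their zero locus. Suppose that no non-trivial linear combination of the covectors $df_i\in T^*_uU_k$ lies in $\Nilp_U$. Then $\Psi(\CA_Y)$ vanishes on a neighborhood of $u$.
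\end{prop}

The rest of this subsection contains the proof. The case $d=0$ is Lemma \ref{l:van}(a). For $d>1$, apply the case $d=1$ to the hypersurface $\widetilde Y\subset U\times\BP^{d-1}$ at each point of $\{u\}\times\BP^{d-1}$, and use Lemma \ref{l:inc}.

So let $d=1$, and write $f=f_1$. If $df_u$ does not come from $T^*\Bun_G$, then $Y\to\Bun_G$ is smooth at $u$, and we are done. We therefore assume that $df_u$ is a non-nilpotent Higgs field $A$ on the bundle $\CP$ corresponding to $u$.

\sssec{}
Let $\CH^\lambda\subset\CH^{\le\lambda}$ be the Hecke stacks that classify modifications $\CP\rightsquigarrow\CP'$ at one point, of type $\lambda$ and of type $\le\lambda$, respectively. The maps $\hl$ and $\hr$ remember $\CP$ and $\CP'$.

\begin{lem}\label{l:Lie}
There exists a modification $\CP\rightsquigarrow\CP'$, of some type $\lambda$ and at some point $x\in X(k)$, such that $A$ defines a regular Higgs field $A'$ on $\CP'$, and:

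\noindent{\em(i)} At this point of $\CH^\lambda$, we have $\hl^*A=(s\times\hr)^*(\xi,A')$ with $0\ne\xi\in T^*_xX$.

\noindent{\em(ii)} It is isolated among the modifications $\CP_2\rightsquigarrow\CP'$ at $x$ of type $\le\lambda$ for which $A'$ is regular on $\CP_2$.

\noindent{\em(iii)} It is a reduced isolated point of the scheme of modifications $\CP\rightsquigarrow\CP''$ at $x$ of type $\lambda$ for which $A$ is regular on $\CP''$.
\end{lem}

\begin{proof}
We take the modification of \cite[Sect.~20.5]{AGKRRV1}. Namely, we choose $x$ so that $A_x$ is not nilpotent. On the formal disc at $x$, the pair $(\CP,A)$ reduces to the centralizer $M$ of the semi-simple part of $A_x$. We let $\lambda$ be a central cocharacter of $M$, with centralizer $M$, such that $\langle A_x,\lambda\rangle\ne0$. Here we use that the central cocharacters span the center of $\fm$, as $p$ is very good.

Points (i) and (ii) are proved in \cite[Sects.~20.6--20.8]{AGKRRV1}. The tangent space of the scheme in (iii) is the kernel of $\on{ad}_A$ on
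$$\fg_\CP(\CO_x)/(\fg_\CP(\CO_x)\cap\fg_{\CP'}(\CO_x)).$$
This space is a finite-dimensional quotient of $(\fg/\fm)\otimes\CO_x$, on which $\on{ad}_A$ is invertible. So the kernel is zero.
\end{proof}

\sssec{Two modifications}
Let $V$ be the irreducible representation corresponding to $\lambda$, and put $m=\dim\Gr^\lambda$. Set
$$T:=U\underset{\Bun_G,\hl}\times\CH^\lambda,\qquad D:=T\underset{X\times\Bun_G}\times\CH^{\le\lambda},$$
where the second fiber product uses $s\times\hr$ on both sides. Thus $D$ classifies a point of $U$, with bundle $\CP_1$, and two modifications $\CP_1\rightsquigarrow\CP''$ and $\CP_2\rightsquigarrow\CP''$ at the same point.

Let $\pi:D\to T$ be the projection, which is proper. Let $\delta:T\to D$ be the diagonal section, and let $q:D\to\Bun_G$ be the map that remembers $\CP_2$. We denote by $T_0$ and $D_0$ the preimages of $Y$. Let $t\in T_0(k)$ be the point given by $u$ and Lemma \ref{l:Lie}. Put
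$$\CN:=\Psi\bigl((q^*\CA_K\otimes\CS_V)|_{D_0}\bigr).$$

By Lemma \ref{l:Lie}(i), the scheme $T_0$ is smooth at $t$, and the image of its tangent space under $s\times\hr$ is the kernel of $(\xi,A')$. Since $\xi\ne0$, the map $\hr:T_0\to\Bun_G$ is smooth at $t$. By base change and Lemma \ref{l:van}(b),
\begin{equation}\label{e:push}
\pi_*\CN=0\quad\text{near }t.
\end{equation}

\sssec{}\label{sss:noncrit}
We claim that $\CN$ vanishes near every point $z\in\pi^{-1}(t)$ at which $A'$ is not regular on $\CP_2$.

Choose a smooth map $B\to X\times\Bun_G$, whose image contains $(x,\CP_2)$, over which the fibration $s\times\hl:\CH^{\le\lambda}\to X\times\Bun_G$ becomes $B\times\Gr^{\le\lambda}$. Let $G_n$ be a jet group through which the arc group acts on $\Gr^{\le\lambda}$. The action gives a smooth map
$$B\times G_n\times\Gr^{\le\lambda}\to\CH^{\le\lambda}.$$
Let $\widetilde D_0\to D_0$ be its base change. By equivariance, the pullback of $q^*\CA_K\otimes\CS_V$ to $\widetilde D_0$ is also the pullback of $\CA_B\boxtimes\IC_V$ along the projection
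\begin{equation}\label{e:proj}
\widetilde D_0\to B\times\Gr^{\le\lambda}.
\end{equation}

The fibers of \eqref{e:proj} have the form $G_n\times_{X\times\Bun_G}T_0$. Consider a point over $z$ whose $G_n$-coordinate is $1$. There the tangent space of $G_n$ maps onto the image of $\fg_{\CP_2}(\CO_x)$ in $H^1(X,\fg_{\CP'})$. By assumption, $A'$ does not annihilate this image. So $G_n$ and $T_0$ are transversal, and \eqref{e:proj} is smooth at this point.

Since $\Psi(\CA_B\boxtimes\IC_V)=0$, the claim follows from smooth base change and Lemma \ref{l:cons}.

\sssec{}\label{sss:isol}
We deduce that $\CN$ vanishes near $\delta(t)$. Let $\Sigma$ be the complement of the largest open subset on which $\CN$ vanishes, and suppose that $\delta(t)\in\Sigma$. By Sect.~\ref{sss:noncrit} and Lemma \ref{l:Lie}(ii), the point $\delta(t)$ is isolated in $\Sigma\cap\pi^{-1}(t)$.

Hence, over an \'etale neighborhood of $t$, there is an open and closed subset $\Sigma'\subset\Sigma$ that contains $\delta(t)$ and is finite over the base. The object $\pi_*(\CN|_{\Sigma'})$ is a direct summand of $\pi_*\CN$. By \eqref{e:push} and Lemma \ref{l:cons}, we get $\CN|_{\Sigma'}=0$. This contradicts $\delta(t)\in\Sigma$.

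\sssec{The local equation}
Near $\delta(t)$, the map $\pi$ is smooth of relative dimension $m$, and $\CS_V$ is a shift of the constant sheaf. Let $q_1:D\to U$ be the projection. Since $U\to\Bun_G$ is smooth, on an \'etale neighborhood of $\delta(t)$ we can lift $q$ to a map $q_2:D\to U$ that agrees with $q_1$ on $\delta(T)$.

Let $v_1,\dots,v_m$ be local equations of $\delta(T)$. Then
$$f\circ q_1=f\circ q_2+\sum_i v_iw_i$$
for some functions $w_i$. We claim that the map
\begin{equation}\label{e:etale}
(q_2,s,v,w):D\to U\times X\times\BA^m\times\BA^m
\end{equation}
is \'etale at $\delta(t)$.

Both sides are smooth over $S$, of the same dimension. The common kernel of $dq_2$, $ds$ and $dv$ is the tangent space to $\delta(\Gr^\lambda)$, where $\Gr^\lambda$ is the fiber of $T$ over $(u,x)$. So we have to show that the zero scheme of $w$ on $\delta(\Gr^\lambda)$ is a reduced point near $\delta(t)$.

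Differentiate the equation along the fibers of $\pi$, on which $q_1$ is constant. At a point $\CP\rightsquigarrow\CP''$ of $\Gr^\lambda$, we find that $\sum w_i\,dv_i=-A\circ dq$ on the vertical tangent space. This space is
$$\fg_{\CP''}(\CO_x)/(\fg_{\CP''}(\CO_x)\cap\fg_\CP(\CO_x)),$$
and $A\circ dq$ is, up to sign, the residue pairing with $A$. Hence the zero scheme of $w$ is the scheme in Lemma \ref{l:Lie}(iii). This proves the claim.

\sssec{}
Under \eqref{e:etale}, the subscheme $D_0$ is the preimage of the hypersurface
$$Y':=\Bigl\{f+\sum_i v_iw_i=0\Bigr\}\subset U\times\BA^m\times\BA^m.$$
By Sect.~\ref{sss:isol}, smooth base change and Lemma \ref{l:cons}, the object $\Psi(\CA_{Y'})$ vanishes near $(u,0,0)$.

Now apply Lemma \ref{l:inc} to the functions $f,v_1,\dots,v_m$ on $U\times\BA^m$, whose zero locus is $Y$. The chart $a_0\ne0$ of the corresponding $\widetilde Y$ is $Y'$. On each chart $a_i\ne0$ with $i\ge1$, the scheme $\widetilde Y$ is smooth over $U$, so Lemma \ref{l:van}(a) applies there. Thus the hypothesis of Lemma \ref{l:inc} holds at $(u,0)$. This proves Proposition \ref{p:slice}. \qed

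\ssec{The support of the universal eigensheaf}

\sssec{}
Let $\bJ\subset\bQ_K$ be the kernel of the functor $\CC\otimes\Sp(-)$. It is a tensor ideal, closed under colimits. It suffices to show that $\sO_K\in\bJ$.

The category $\bQ_K$ is rigid. So its quotient by the \emph{compact} objects of $\bJ$ is given by an idempotent algebra $\CL$, and the fiber of $\sO_K\to\CL$ lies in $\bJ$. A compact object belongs to $\bJ$ if and only if it is killed by $\CL$. We will show that $\CL=0$.

\begin{lem}\label{l:supp}
Let $U\to\Bun_G$ be smooth, and let $Z^\circ$ be the set of points $y\in U(K)$ such that $y^*\CA_U\notin\bJ$. Then $Z^\circ$ is constructible, and $\CL\otimes\CA_U$ vanishes outside its closure.
\end{lem}

\begin{proof}
Let $\delta_y\in\bM_K$ be the $!$-direct image of $\sfe$ from the point $y$. By Proposition \ref{p:zero}, we have $y^*\CA_U\simeq\coeff(\delta_y)$. The sheaf $\sfs\star(\Delta_!\sfe|_{\Bun_G\times U})$ is compact and tempered. So it corresponds to a compact object $\CK\in\bQ_K(U_K)$, whose fibers are the compact objects $y^*\CK\simeq\coeff(\sfs\star\delta_y)$.

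The object $\sfs$ is built from the $\IC_V$, and $\sft$ is built from the $\IC_V\star\sfs$. Each $\IC_V$ acts through $\bR_K$. Hence $y^*\CK$ and $y^*\CA_U$ generate the same cocomplete ideal of $\bQ_K$. It follows that
$$y\notin Z^\circ\ \Leftrightarrow\ \CL\otimes y^*\CK=0\ \Leftrightarrow\ \CL\otimes y^*\CA_U=0.$$
The middle condition can be checked after applying $\Loc$. So it depends only on the support of the perfect complex $\Loc(y^*\CK)$ in $\LocSys^\dr_\cG$.

The object $\CK$ lies in the thick subcategory generated by finitely many objects $\sO_K\otimes\ins(V\otimes\CG)$, with $\CG$ constructible on $X^J\times U_K$. Any irreducible subvariety of $U_K$ has a smooth dense open subset $Z'$ over which these $\CG$ are ULA. For a closed point $\sigma$ of $\LocSys^\dr_\cG$, the fiber of $\CK|_{Z'}$ at $\sigma$ is then a complex of lisse D-modules on $Z'$, whose formation commutes with $y^*$. So the support of $\Loc(y^*\CK)$ is the same for all $y\in Z'(K)$. By Noetherian induction, $Z^\circ$ is constructible.

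Outside the closure of $Z^\circ$, the ordinary sheaf $\Poinc(\CL\otimes\CA_U)$ has zero $*$-fibers at all $K$-points. A sheaf with this property is zero. Indeed, the usual t-structure on $\Shv(-)$ is left- and right-complete \cite[Sect.~1.1]{AGKRRV1}, and every object of its heart is a union of constructible subsheaves. We conclude by Proposition \ref{p:zero}(a).
\end{proof}

\ssec{End of the proof}

\sssec{}
Suppose that $\CL\ne0$. Then $\CL\otimes\CA_K\ne0$, because $\CA_K\circ\CW_K\simeq\sO_K$. By Lemma \ref{l:supp}, the fiber of $\CA_K$ at some $G$-bundle on $X_K$ does not lie in $\bJ$.

This bundle extends over $S$. To see this, reduce it to a Borel subgroup and extend the induced bundle for the Cartan. Then use a regular dominant coweight to move the reduction $p$-adically close to the split one.

Hence we can choose a connected affine scheme $U$, smooth over $\Bun_G$, such that the closure $Z\subset U$ of $Z^\circ$ meets the special fiber. Put $n=\dim U_k$ and $d=\dim Z_k$.

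\sssec{}
All these schemes descend to a finite extension of $W(k)$. So the special fiber of each irreducible component of $Z$ is either empty or of the same pure dimension as its generic fiber. The set $Z_K\setminus Z^\circ$ is constructible and nowhere dense in $Z_K$. Hence its closure meets $U_k$ in dimension less than $d$.

Take a general point $u$ on a $d$-dimensional component of $Z_k$. It has the following properties:
\begin{itemize}
\item $(Z_k)_{\on{red}}$ is smooth at $u$;
\item $u$ does not lie in the closure of $Z_K\setminus Z^\circ$;
\item the fiber of $\Nilp_U$ at $u$ has dimension at most $n-d$.
\end{itemize}

Choose functions $f_1,\dots,f_d$ on $U$ that vanish at $u$ and whose differentials span a general $d$-plane in $T^*_uU_k$. This plane meets $\Nilp_U$ only at $0$, and it maps isomorphically to the cotangent space of $(Z_k)_{\on{red}}$. Let $Y$ be the zero locus of the $f_i$. By Proposition \ref{p:slice}, the object $\Psi(\CA_Y)$ vanishes near $u$.

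\sssec{}
After shrinking $U$ around $u$, the scheme $Y\cap Z$ is quasi-finite over $S$. The scheme $Z$ has dimension $d+1$ at $u$, and $Y\cap Z$ is cut out of it by $d$ equations. So some point $y\in(Y\cap Z)(K)$ specializes to $u$. By the choice of $u$, we have $y\in Z^\circ$.

By Lemma \ref{l:supp}, the object $\CL\otimes\CA_Y$ is supported on the finite set $(Y\cap Z)_K$. So it has $y_*(\CL\otimes y^*\CA_U)$ as a direct summand. Tensoring by $\CL$ does not change $\Psi$, and $y$ extends to a section $S\to Y$ through $u$. Therefore $\Psi(\CA_Y)$ has the direct summand
$$u_*\bigl(\CC\otimes\Sp(y^*\CA_U)\bigr).$$
This summand is non-zero because $y\in Z^\circ$, which is a contradiction.

Hence $\CL=0$, and so $\CC\simeq\CC\otimes\Sp(\sO_K)=0$. This proves Theorem \ref{t:cons}. \qed

\section{Applications}\label{s:appl}

\ssec{The tensor structure}

Theorem \ref{t:main} shows that $\sO\simeq\coeff(\CW)$, and that $\Coh_\Nilp(\LocSys^\ell_\cG)=\coeff(\bM^c)$. It also shows that $\bM^\temp$ is the essential image of $\Poinc$. We obtain:

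\begin{cor}\hfill

\noindent{\em(a)} The subcategories $\Coh_\Nilp(\LocSys^\ell_\cG)\subset\QCoh(\LocSys^\ell_\cG)$ of $\Rep(\cG)_\Ran$ do not depend on the lift of $X$, on $x_0$, or on the isomorphisms $K\simeq\mathbb C\simeq\sfe$. The same holds for $\Shv(\Bun_G)^\temp$.

\noindent{\em(b)} The functor $\coeff$ is fully faithful on $\Shv(\Bun_G)^\temp$ and on $\Shv(\Bun_G)^c$.

\noindent{\em(c)} The category $\Shv(\Bun_G)^\temp$ has a unique symmetric monoidal structure for which $\Poinc$ is symmetric monoidal. It is rigid, and its unit is $\CW$.
\end{cor}

\ssec{Functoriality}

Let $\cH\to\cG$ be a homomorphism of connected reductive groups. Suppose that $p$ satisfies our assumptions for both $G$ and $H$. Restriction of representations gives a symmetric monoidal functor $\on{Res}:\Rep(\cG)_\Ran\to\Rep(\cH)_\Ran$.

\begin{cor}
The functor $\on{Res}$ descends to a symmetric monoidal functor
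$$\Shv(\Bun_G)^\temp\to\Shv(\Bun_H)^\temp.$$
If $\cH\to\cG$ is injective, it induces an equivalence
$$\Rep(\cH)_\Ran\underset{\Rep(\cG)_\Ran}\otimes\Shv(\Bun_G)^\temp\simeq\Shv(\Bun_H)^\temp.$$
\end{cor}

\begin{proof}
By Theorem \ref{t:main}, we have to show that $\sO_\cH$ is a module over the idempotent algebra $\on{Res}(\sO_\cG)$, and that the two coincide in the injective case. Since $\on{Res}$ commutes with $\Sp$, we may check this with D-modules. There the first assertion holds because $\Loc$ intertwines $\on{Res}$ with pullback along $\LocSys^\dr_\cH\to\LocSys^\dr_\cG$.

In the injective case $\cG/\cH$ is affine, so $\Rep(\cH)$ is the category of $\CO(\cG/\cH)$-modules in $\Rep(\cG)$. By \cite[Sect.~12.3]{AGKRRV1}, the category $\bR^\dr_\cH$ is then that of modules over the factorization homology $\mathsf B\in\bR^\dr_\cG$ of this algebra.

By \cite[Sect.~12.2]{AGKRRV1}, the algebra $\Loc(\mathsf B)$ corepresents horizontal sections of the associated bundle with fiber $\cG/\cH$. It is connective, because $\CO(\cG/\cH)$ is a sifted colimit of free connective algebras and de Rham homology is right t-exact. So its relative spectrum is $\LocSys^\dr_\cH$. Hence
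$$\bR^\dr_\cH\underset{\bR^\dr_\cG}\otimes\QCoh(\LocSys^\dr_\cG)\simeq\QCoh(\LocSys^\dr_\cH),$$
which is the second assertion.
\end{proof}

\ssec{Relation to the restricted theory}

An $\ell$-adic $\cG$-local system $\sigma$ on $X$ defines a symmetric monoidal functor $\ev_\sigma:\bR\to\Vect$. The next statement says that $\sigma$ is a point of $\LocSys^\ell_\cG$.

\begin{cor}
We have $\ev_\sigma(\sO)\simeq\sfe$. In particular, there is a non-zero Hecke eigensheaf with eigenvalue $\sigma$.
\end{cor}

\begin{proof}
The local system $\sigma$ extends to the lifted curve. By proper base change, $\ev_\sigma\circ\Sp\simeq\ev_{\sigma_K}$. The latter functor factors through $\Loc$, which gives the first assertion.

The category of eigensheaves is $\bM\otimes_\bR\Vect$ \cite[Sect.~13.5]{AGKRRV1}. By Theorem \ref{t:main}(a), it has $\bQ\otimes_\bR\Vect\simeq\Vect$ as a retract.
\end{proof}

\sssec{}
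By \cite[Theorem 1.3.9]{GR}, the equivalence \eqref{e:restr} holds over those components of $\LocSys^\restr_\cG$ that carry a non-zero eigensheaf. Thus Theorem \ref{t:main} gives back \eqref{e:restr}, which was first obtained in \cite{OAI} under slightly different hypotheses on $k$.

\begin{thebibliography}{AGKRRV2}

\bibitem[AG]{AG} D.~Arinkin and D.~Gaitsgory, {\it Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. {\bf 21} (2015), 1--199.

\bibitem[AGKRRV1]{AGKRRV1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, {\it The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[AGKRRV2]{AGKRRV2} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, {\it Duality for automorphic sheaves with nilpotent singular support}, arXiv:2012.07665.

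\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[Be]{Be} D.~Beraldo, {\it On the geometric Ramanujan conjecture}, arXiv:2103.17211.

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, {\it Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Ga1]{Ga1} D.~Gaitsgory, {\it Outline of the proof of the geometric Langlands conjecture for $GL(2)$}, arXiv:1302.2506.

\bibitem[Ga2]{Ga2} D.~Gaitsgory, {\it Local and global Langlands conjecture(s) over function fields}, arXiv:2509.24902.

\bibitem[GLC]{GLC} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and N.~Rozenblyum (in varying combinations), {\it Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, {\it Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

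\bibitem[HS]{HS} D.~Hansen and P.~Scholze, {\it Relative perversity}, Comm. Amer. Math. Soc. {\bf 3} (2023), 631--668.

\bibitem[Lin]{Lin} K.~Lin, {\it Poincar\'e series and miraculous duality}, arXiv:2211.05282.

\bibitem[OAI]{OAI} OpenAI, {\it The restricted geometric Langlands equivalence in positive characteristic}, preprint (September 2026), github.com/openai/math.

\bibitem[Sch]{Sch} P.~Scholze, {\it Geometric Langlands (after Gaitsgory, Raskin, \dots)}, S\'eminaire Bourbaki, Exp.~1252 (2026).

\end{thebibliography}

\end{document}
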